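\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumk}{\sum_{k=1}^{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Multigrid Monte Carlo for Interacting Fields as a Schwarz Method}
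\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goodman and Sokal introduced multigrid Monte Carlo to remove critical slowing down from simulations of lattice fields, but its convergence theory has been confined to Gaussian measures.
We prove that it achieves this goal for two classes of interacting fields.
A heat-bath update is an exact local solver for the relative entropy, and we estimate the total gain of these solvers by an additive Schwarz argument that allows overlapping subspaces and nonconvex actions.
For uniformly convex gradient fields, a randomized multigrid cycle contracts the relative entropy at a rate independent of the lattice size and the mass.
For the renormalized $\varphi^4$ model in dimensions two and three, in any fixed volume and throughout the high-temperature phase, the V-cycle mixes from a warm start in a number of cycles polylogarithmic in the number of sites.
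Its dynamic critical exponent in the continuum limit is therefore zero, while that of the single-site heat bath is at least two.
\end{abstract}

\noindent\textbf{Key words.} multigrid Monte Carlo, additive Schwarz method, critical slowing down, relative entropy, $\varphi^4$ model

\smallskip
\noindent\textbf{AMS subject classifications.} 65C05, 65N55, 60J22, 81T25

\section{Introduction}
\label{Sec:Intro}

Local Markov chains for lattice fields slow down as the correlation length grows.
If this length is $\xi$ lattice spacings, a typical autocorrelation time is $\xi^{z}$ sweeps, with a dynamic critical exponent $z\approx2$.
Gauss--Seidel iteration suffers from the same defect on elliptic problems, where multigrid methods cure it.
Goodman and Sokal~\cite{GS86,GS89} therefore proposed to resample the field along coarse-grid functions as well as at single sites.
Their method, multigrid Monte Carlo, has also been used in Bayesian computation~\cite{LS}.

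For Gaussian fields the method is a linear multigrid iteration with added noise, and $z=0$ follows from deterministic theory~\cite{GS89}.
A general theory of this case is due to Kazashi, M\"uller, and Scheichl~\cite{KMS}.
For interacting fields there are experiments and heuristic criteria~\cite{GS89,GP}.
To our knowledge, it has remained open whether the method provably removes critical slowing down in any such model.

Other results on sampling do not answer this question.
Bauerschmidt and Dagallier~\cite{BD} proved a logarithmic Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, uniformly in the lattice spacing $\eps$.
It concerns local dynamics, whose time scale corresponds to $\eps^{-2}$ sweeps.
The dimension-free bounds for function-space samplers in~\cite{HSV} require a density with respect to a Gaussian measure, whereas $\varphi^4_3$ is singular with respect to the free field~\cite{BG21}.
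Recent spectral gap bounds for hit-and-run and Gibbs samplers~\cite{KV,LO} lose powers of the dimension.
Closest to our work is the entropy contraction theorem of Ascolani, Lavenant, and Zanella~\cite{ALZ} for the Gibbs sampler.
It assumes a smooth, strongly convex action and a direct sum of coordinate blocks.
Multigrid spaces overlap, and the $\varphi^4$ action has an unbounded Hessian and a double well that deepens without bound as $\eps\to0$.

Our starting point is Park's theory of additive Schwarz methods for convex optimization~\cite{Park}.
It identifies a family of local solves with one gradient step, taken in the geometry given by the infimal convolution of the local energies.
This replaces the linear error equation by two inequalities for Bregman distances.
We apply the same idea to the relative entropy, for which a heat-bath update is an exact local solver.
The resulting estimate involves the action only through Bregman distances based at the current sample.
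Consequently the two inequalities are needed only at typical fields.

We give two applications on a lattice with $N$ sites.
For uniformly convex gradient fields in any dimension, the contraction rate is independent of $N$ and of the mass.
For the renormalized $\varphi^4$ model in dimensions two and three, the deterministic V-cycle mixes from a warm start in $O(\log^{14}N)$ cycles, and integrated autocorrelation times obey the same bound.
We know of no earlier proof of a subpolynomial autocorrelation time for a sampler of $\varphi^4_3$ with nearly linear cost per step.
The $\varphi^4$ result concerns the continuum limit at bounded susceptibility.
It does not cover the approach to the critical point at fixed lattice coupling, where the experiments in~\cite{GS89} show that slowing down persists.

Section~\ref{Sec:Pre} collects facts on relative entropy, and Section~\ref{Sec:Schwarz} develops the abstract theory.
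Section~\ref{Sec:ML} describes the multilevel decomposition.
The two applications occupy Section~\ref{Sec:App}, and Section~\ref{Sec:Con} lists what remains open.
Three technical proofs are deferred to Appendix~\ref{App}.

\section{Preliminaries}
\label{Sec:Pre}

Let $V$ be a finite-dimensional Euclidean space with inner product $(\cdot,\cdot)$ and norm $|\cdot|$.
We call $U\in C^2(V)$ an \emph{action} if $U'$ grows at most polynomially and $U(v)\ge c|v|^2-C$ for some $c,C>0$.
The target is the probability measure $\pi\propto e^{-U}$.
Convexity is not assumed, so the Bregman distance
\[
D_U(u,v)=U(u)-U(v)-(U'(v),u-v)
\]
may be negative.

We write $H(\mu|\nu)$ for relative entropy and put $H(\mu)=H(\mu|\pi)$.
We use the chain rule, the data processing inequality, convexity, lower semicontinuity, and Pinsker's inequality without comment.
The Hellinger distance, defined by $d_{\rm H}(\mu,\nu)^2=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$, satisfies~\cite{BM}
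\begin{equation}
\label{Hell}
d_{\rm H}(\mu,\nu)^2\le H(\mu|\nu)\le\left(2+\log\|d\mu/d\nu\|_\infty\right)d_{\rm H}(\mu,\nu)^2 .
\end{equation}

The measure $\pi$ satisfies the \emph{logarithmic Sobolev inequality} with constant $\gamma>0$ if
\begin{equation}
\label{LSI}
H(f\pi)\le\frac1{2\gamma}\int|\nabla\log f|^2f\,d\pi
\end{equation}
for all smooth positive probability densities $f$.
We need two consequences of~\eqref{LSI}.
The first is Herbst's bound~\cite{Ledoux}: if $\pi$ is centered, then
\begin{equation}
\label{Herbst}
\int e^{(g,v)}\,d\pi(v)\le e^{|g|^2/(2\gamma)},\qquad g\in V.
\end{equation}
The second is the estimate for the forward step of the proximal sampler~\cite{CCSW}: if $\mathcal N_t$ is the centered Gaussian measure with covariance $tI$, then
\begin{equation}
\label{heat}
H(\mu*\mathcal N_t\,|\,\pi*\mathcal N_t)\le\frac{H(\mu)}{1+\gamma t}.
\end{equation}

Finally, let $\bV=V_1\times\dots\times V_m$ with $V_k=\R^{n_k}$.
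We identify the block $w_k$ of $w\in\bV$ with its extension by zero.
For a measure $\nu$ on $\bV$, let $\nu_{-k}$ be the marginal of all blocks except the $k$th.
The next lemma is the transport argument of~\cite{ALZ} with its remainder retained.
It is proved in Appendix~\ref{App:KR}.

\begin{lemma}
\label{Lem:KR}
Let $\hat U$ be an action on $\bV$, let $\rho\propto e^{-\hat U}$, and let $d\nu/d\rho$ be bounded and bounded away from zero.
Let $T$ be the Knothe--Rosenblatt map from $\nu$ to $\rho$, and put $w=T(z)-z$.
For $0<\theta<1$,
\[
\sumk\bigl(H(\nu|\rho)-H(\nu_{-k}|\rho_{-k})\bigr)\ge\theta H(\nu|\rho)
+\int\Bigl(\theta D_{\hat U}(z+w,z)-\sumk D_{\hat U}(z+\theta w_k,z)\Bigr)d\nu(z).
\]
\end{lemma}

\section{Schwarz methods for sampling}
\label{Sec:Schwarz}

Let $R_k^*\colon V_k\to V$ be linear maps with $V=\sumk R_k^*V_k$.
The sum need not be direct.
Put $\bR w=\sumk R_k^*w_k$, and let $\Pi$ be the orthogonal projection of $\bV$ onto $\ker\bR$.
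The infimal convolution of the local squared norms defines the \emph{additive Schwarz norm}
\[
\|v\|_{\AS}^2=\min\Bigl\{\sumk|w_k|^2:\ \bR w=v\Bigr\}.
\]
The minimizer depends linearly on $v$ and is denoted by $\bR^+v$.
Every $w\in\bV$ satisfies
\begin{equation}
\label{Pyth}
w=\bR^+\bR w+\Pi w,\qquad |w|^2=\|\bR w\|_{\AS}^2+|\Pi w|^2 .
\end{equation}

The \emph{heat-bath kernel} $P_k$ replaces $\varphi$ by a sample from $\pi$ conditioned on $\varphi+R_k^*V_k$.
Let $q_k\colon V\to V/R_k^*V_k$ be the quotient map, and let $q_k\mu$ denote the image of $\mu$.
By the chain rule, $\mu P_k$ minimizes $H$ among all measures with image $q_k\mu$.
Thus $P_k$ is an exact local solver for $H$.
Its gain is
\begin{equation}
\label{gain}
\delta_k(\mu):=H(\mu)-H(\mu P_k)=H(\mu)-H(q_k\mu|q_k\pi)=H(\mu|\mu P_k)=\min_{\nu=\nu P_k}H(\mu|\nu).
\end{equation}

\begin{algorithm}[Schwarz Monte Carlo cycle]
\label{Alg}
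Given $\varphi\in V$, apply $P_{k_1},\dots,P_{k_q}$ in turn.
\begin{itemize}
\item In the \emph{deterministic cycle}, $k_1,\dots,k_q$ is a fixed list containing every index.
\item In the \emph{randomized cycle}, $q=m$ and the indices are independent and uniformly distributed.
\end{itemize}
The kernel of one cycle is denoted by $\cP$.
\end{algorithm}

For $M\ge0$ let $U_M=U+\frac M2|\cdot|^2$.
The following two conditions refer to a point $\varphi\in V$ and to constants $\sigma,\omega>0$.

\begin{assumption}[stable decomposition]
\label{Ass:stable}
$D_{U_M}(\varphi+v,\varphi)\ge\frac\sigma2\|v\|_{\AS}^2$ for all $v\in V$.
\end{assumption}

\begin{assumption}[local stability]
\label{Ass:local}
$D_{U_M}(\varphi+R_k^*w_k,\varphi)\le\frac\omega2|w_k|^2$ for all $k$ and $w_k\in V_k$.
\end{assumption}

They will be used through the remainder
\[
r(\varphi,w)=\sumk D_{U_M}(\varphi+\theta R_k^*w_k,\varphi)-\theta D_{U_M}(\varphi+\bR w,\varphi)
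+\frac{\theta\sigma}2\left(\theta|w|^2-|\Pi w|^2\right).
\]
Suppose that Assumption~\ref{Ass:stable} holds at $\varphi$, and that the inequality of Assumption~\ref{Ass:local} holds for the vectors $\theta w_k$.
Then~\eqref{Pyth} gives
\begin{equation}
\label{rneg}
r(\varphi,w)\le\frac\theta2\bigl(\theta(\omega+\sigma)-\sigma\bigr)|w|^2\le0
\qquad\text{if }\theta\le\frac{\sigma}{\omega+\sigma}.
\end{equation}
The next lemma requires neither assumption.

\begin{lemma}[additive Schwarz lemma for entropy]
\label{Lem:ASM}
Let $\sigma>0$, $0<\theta<1$, and $M\ge0$.
If $M=0$, put $\tau=1$.
If $M>0$, assume~\eqref{LSI} and put $\tau=\gamma/(\gamma+M)$.
Let $\mu=f\pi$, where $f\le B$ and $f$ is bounded away from zero.
Then there are random vectors $z,z'\in\bV$ such that
\begin{equation}
\label{ASM}
\sumk\delta_k(\mu)\ge\theta\tau H(\mu)-\E\,r(\bR z,z'-z).
\end{equation}
Moreover, $\bR z$ has law $\mu$, the law of $\bR z'$ is at most $B\pi$, and each of $\Pi z$ and $\Pi z'$ is a centered Gaussian vector with covariance $\sigma^{-1}\Pi$.
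\end{lemma}

\begin{proof}
Given $\varphi$, set
\[
y=\varphi+M^{-1/2}\zeta,\qquad z=\bR^+\varphi+\xi,
\]
where $\zeta$ and $\xi$ are independent centered Gaussian vectors with covariances $I$ and $\sigma^{-1}\Pi$.
If $M=0$, omit $y$.
Let $\hat\mu$ and $\hat\pi$ be the laws of $(y,z)$ when $\varphi$ has law $\mu$ and $\pi$, respectively.
Since $\varphi=\bR z$, we have $H(\hat\mu|\hat\pi)=H(\mu)$.

Under $\hat\pi$, the conditional law $\rho_y$ of $z$ given $y$ has the action
\[
\hat U_y(z)=U(\bR z)+\frac M2|\bR z-y|^2+\frac\sigma2|\Pi z|^2 .
\]
Under $\hat\mu$, the conditional law $\nu_y$ is proportional to $f(\bR z)\rho_y$.
Below, $\E$ refers to $\hat\mu$.
The chain rule and~\eqref{heat} give
\begin{equation}
\label{ASM1}
\E\,H(\nu_y|\rho_y)\ge\tau H(\mu).
\end{equation}

The blocks of $z$ other than the $k$th determine $q_k\varphi$.
Hence the relative entropy of the two laws of $(y,(z_j)_{j\ne k})$ is at least $H(q_k\mu|q_k\pi)$.
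The chain rule and~\eqref{gain} then yield
\begin{equation}
\label{ASM2}
\E\left[H(\nu_y|\rho_y)-H\bigl((\nu_y)_{-k}|(\rho_y)_{-k}\bigr)\right]\le\delta_k(\mu).
\end{equation}

Apply Lemma~\ref{Lem:KR} for each $y$, with transport map $T_y$, and put $z'=T_y(z)$.
For every $w\in\bV$,
\[
D_{\hat U_y}(z+w,z)=D_{U_M}(\bR z+\bR w,\bR z)+\frac\sigma2|\Pi w|^2 .
\]
Since $|\Pi w_k|\le|w_k|$, the integrand in Lemma~\ref{Lem:KR} is at least $-r(\bR z,z'-z)$.
Averaging over $y$ and using~\eqref{ASM1} and~\eqref{ASM2} proves~\eqref{ASM}.

Given $y$, the vector $z'$ has law $\rho_y$, under which $\Pi z'$ has the stated Gaussian law.
The law of $y$ under $\hat\mu$ is at most $B$ times its law under $\hat\pi$.
Therefore the law of $\bR z'$ is at most $B\pi$.
\end{proof}

\begin{theorem}
\label{Thm:abstract}
Suppose that Assumptions~\ref{Ass:stable} and~\ref{Ass:local} hold with $M=0$ at every $\varphi\in V$, and let $\theta=\sigma/(\omega+\sigma)$.
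Then
\begin{equation}
\label{fact}
\sumk\delta_k(\mu)\ge\theta H(\mu)\qquad\text{whenever }H(\mu)<\infty .
\end{equation}
The randomized cycle satisfies $H(\mu\cP)\le e^{-\theta}H(\mu)$.
The deterministic cycle satisfies $\|\cP g\|_{L^2(\pi)}^2\le(1-\frac{\theta}{mq})\|g\|_{L^2(\pi)}^2$ for all $g$ of mean zero.
\end{theorem}

\begin{proof}
For densities bounded above and away from zero, \eqref{fact} follows from Lemma~\ref{Lem:ASM} and~\eqref{rneg}.
A general density can be truncated to $[1/s,s]$ and normalized, giving measures $\mu_s\to\mu$ in total variation with $H(\mu_s)\to H(\mu)$.
Lower semicontinuity of $H(\mu_sP_k)$ gives $\limsup\delta_k(\mu_s)\le\delta_k(\mu)$, and~\eqref{fact} follows.
By convexity of $H$, a uniformly chosen update multiplies $H$ by at most $1-\theta/m$.
This proves the claim for the randomized cycle.

Next take $\mu=(1+tg)\pi$ with $g$ bounded and of mean zero, and let $t\to0$.
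We obtain $\sumk\|g-P_kg\|^2\ge\theta\|g\|^2$ in $L^2(\pi)$, where each $P_k$ is an orthogonal projection.
This extends to all $g$ of mean zero.
Let $g_0=g,g_1,\dots,g_q=\cP g$ be the results of the successive projections.
For each $k$, some $g_i$ lies in the range of $P_k$, so that
\[
\|g-P_kg\|^2\le\|g-g_i\|^2\le q\sum_{j=1}^q\|g_{j-1}-g_j\|^2=q\left(\|g\|^2-\|\cP g\|^2\right).
\]
Summation over $k$ completes the proof.
\end{proof}

The last step is the usual comparison of additive and multiplicative methods; see~\cite{GO}.
It has an analogue for entropy when the density is bounded on both sides.

\begin{lemma}
\label{Lem:cycle}
If $b_-\pi\le\mu\le b_+\pi$ with $b_->0$, then the deterministic cycle satisfies
\[
\sumk\delta_k(\mu)\le mq\left(2+\log\frac{b_+}{b_-}\right)\bigl(H(\mu)-H(\mu\cP)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mu_0=\mu$ and $\mu_i=\mu_{i-1}P_{k_i}$.
All these measures lie between $b_-\pi$ and $b_+\pi$.
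By~\eqref{Hell} and~\eqref{gain},
\[
d_{\rm H}(\mu,\mu_i)^2\le q\sum_{j=1}^qH(\mu_{j-1}|\mu_j)=q\bigl(H(\mu)-H(\mu\cP)\bigr).
\]
If $k_i=k$, then $\delta_k(\mu)\le H(\mu|\mu_i)$ by~\eqref{gain}.
Apply the upper bound in~\eqref{Hell} and sum over $k$.
\end{proof}

\subsection{Relation to the deterministic theory}
In the setting of Lemma~\ref{Lem:KR}, regard $H((\mathrm{id}+w)_\#\nu|\rho)$ as a function of an increasing triangular displacement $w$.
Up to a constant it equals $F(w)+G(w)$, where
\[
F(w)=\int\hat U(z+w(z))\,d\nu,\qquad G(w)=-\sum_i\int\log(1+\partial_iw_i)\,d\nu .
\]
The term $G$ is convex and splits over the blocks, as required of the nonsmooth term in~\cite{Park}.
By the generalized additive Schwarz lemma of~\cite{Park}, the local solves jointly minimize the linearization of $F$ plus an infimal convolution.
Their total gain can therefore be estimated at any trial point.
Lemma~\ref{Lem:KR} is this estimate at the point $\theta(T-\mathrm{id})$ on the segment to the minimizer, and $\omega/\sigma$ plays the role of the additive Schwarz condition number.

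The two auxiliary variables in Lemma~\ref{Lem:ASM} serve different purposes.
The variable $z$ turns overlapping spaces into a direct sum, in the spirit of Griebel's generating systems~\cite{Griebel}.
The variable $y$ adds curvature to the action, as in the proximal sampler and in localization schemes~\cite{CCSW,CE}.
Neither appears in the algorithm.

\section{Multilevel space decomposition}
\label{Sec:ML}

Let $\Lambda=(\eps\mathbb Z/L\mathbb Z)^d$, where $0<\eps\le1\le L=2^J\eps$ and $J\ge2$.
The number of sites is $N=2^{Jd}$.
We take $V=\R^\Lambda$ and write $\int v=\eps^d\sum_xv(x)$ and $(u,v)=\int uv$.
The corresponding $L^p$ norm is $|v|_p$.
Let $\nabla$ be the forward difference quotient, let $A=\nabla^*\nabla$, and put
\[
\|v\|_s^2=|\nabla v|^2+s|v|^2,\qquad s>0.
\]
We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $d$, and $X\approx Y$ if $X\lesssim Y\lesssim X$.

For $0\le j\le J$, let $h_j=2^j\eps$.
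For each node $x\in(h_j\mathbb Z/L\mathbb Z)^d$, let $\psi_{j,x}\in V$ be the periodization of the hat function
\[
y\mapsto\prod_{i=1}^d\left(1-|y_i-x_i|/h_j\right)_+ .
\]
Level $0$ consists of the indicators of sites, and level $J$ of the constant function.
There are at most $2N$ hat functions.
They satisfy $0\le\psi_{j,x}\le1$ and
\begin{equation}
\label{hats}
|\psi_{j,x}|^2\approx h_j^d,\qquad |\nabla\psi_{j,x}|^2\approx h_j^{d-2}\quad(j<J).
\end{equation}

\subsection{Coloring}
On each level $j<J$, sort the nodes into $2^d$ classes by the parities of the coordinates of $x/h_j$.
Together with the constant function, this gives $m=2^dJ+1\lesssim\log N$ classes.
The spaces $R_k^*V_k$ are the spans of these classes.

No site and no edge meets the supports of two hat functions in the same class.
For an action that is a sum of site and edge terms, $P_k$ therefore consists of independent one-dimensional heat-bath updates.
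Assembling them takes $O(N)$ operations.

The \emph{V-cycle} is the deterministic cycle that visits the levels $0,1,\dots,J,\dots,1,0$ and updates all classes on each level.
Thus $q\le2m$.
Apart from the one-dimensional draws, both the V-cycle and the randomized cycle cost $O(N\log N)$.

\subsection{Stable decomposition}
Given $s>0$, let $R_k^*$ map the standard basis of $V_k$ to the functions $\psi_{j,x}/\|\psi_{j,x}\|_s$ of class $k$.
This normalization does not affect the algorithm, and it gives
\begin{equation}
\label{iso}
\|R_k^*w_k\|_s=|w_k| .
\end{equation}
The following estimate is classical in multilevel preconditioning~\cite{BPX,Oswald}.
Appendix~\ref{App:BPX} contains a proof for the periodic lattice.

\begin{lemma}
\label{Lem:BPX}
There is $C_0$, depending only on $d$, such that $\|v\|_{\AS}\le C_0\|v\|_s$ for all $v\in V$ and $s>0$.
\end{lemma}

\section{Applications}
\label{Sec:App}

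\subsection{Uniformly convex gradient fields}
Let $d\ge1$ and consider
\begin{equation}
\label{grad}
U(\varphi)=\int\Bigl(\sum_{i=1}^d\Psi_{x,i}(\nabla_i\varphi(x))+\Phi_x(\varphi(x))\Bigr),
\end{equation}
where $0<\alpha\le\Psi_{x,i}''\le\beta$ and $\alpha s\le\Phi_x''\le\beta s$.
The potentials may depend on the site.
The critical limit is $s\to0$ and $L\to\infty$.

\begin{theorem}
\label{Thm:grad}
For the action~\eqref{grad}, let $\theta=\alpha/(\alpha+C_0^2\beta)$.
The randomized cycle satisfies
\[
H(\mu\cP^t)\le e^{-\theta t}H(\mu),\qquad t\ge0,
\]
for all $\eps$, $L$, and $s$.
The V-cycle contracts the $L^2(\pi)$ norm of mean-zero functions by a factor $1-c\theta/\log^2N$, where $c>0$ depends only on $d$.
\end{theorem}

\begin{proof}
We have $\frac\alpha2\|v\|_s^2\le D_U(\varphi+v,\varphi)\le\frac\beta2\|v\|_s^2$.
By Lemma~\ref{Lem:BPX} and~\eqref{iso}, Assumptions~\ref{Ass:stable} and~\ref{Ass:local} hold with $M=0$, $\sigma=\alpha/C_0^2$, and $\omega=\beta$.
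Apply Theorem~\ref{Thm:abstract}.
\end{proof}

If $U'(0)=0$, the centered Gaussian measure with precision $\beta(A+s)$ has density at most $(\beta/\alpha)^{N/2}$ with respect to $\pi$.
From this start and for fixed $\beta/\alpha$, total variation error $\eta$ is reached after $O(\log(N/\eta))$ randomized cycles.

\subsection{The \texorpdfstring{$\varphi^4$}{phi4} model}
Let $d\in\{2,3\}$ and
\begin{equation}
\label{phi4}
U(\varphi)=\int\Bigl(\frac12|\nabla\varphi|^2+\frac\lambda4\varphi^4+\frac a2\varphi^2\Bigr),\qquad\lambda>0.
\end{equation}
Put $G_s=(A+s)^{-1}$, and let $g_s=G_s(x,x)$ be the diagonal value of its kernel with respect to $\int$.
As $\eps\to0$, the constant $g_1$ grows like $\log(1/\eps)$ for $d=2$ and like $1/\eps$ for $d=3$.

\begin{assumption}
\label{Ass:phi4}
For some $c_0,\gamma>0$, we have $|a+3\lambda g_1|\le c_0\log N$, and $\pi$ satisfies~\eqref{LSI}.
\end{assumption}

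The continuum $\varphi^4_d$ measure is obtained as $\eps\to0$ with
\begin{equation}
\label{counter}
a=a_0-3\lambda g_1+6\lambda^2\int G_1(0,\cdot)^3,\qquad a_0\in\R .
\end{equation}
The last integral is $O(\log N)$, so the first condition holds.
The second is the main theorem of~\cite{BD}.
It states that, under~\eqref{counter}, inequality~\eqref{LSI} holds with $\gamma$ depending only on $\lambda$, $a_0$, and an upper bound for the susceptibility $\int\E_\pi[\varphi(0)\varphi(\cdot)]$.
For all $\lambda>0$ and $a_0\in\R$, such a bound holds uniformly in $\eps$ when $L$ is fixed.
In the high-temperature phase it holds uniformly in $L$ as well.

In the rest of this section and in Appendix~\ref{App:typical}, constants may depend on $d$, $\lambda$, $c_0$, and $\gamma$, but not on $\eps$ or $L$.

\begin{theorem}
\label{Thm:phi4}
Suppose that Assumption~\ref{Ass:phi4} holds, and let $\cP$ be the V-cycle for~\eqref{phi4}.
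There is a constant $C$ such that, for $B\ge1$, $0<\eta<1/2$, and every probability measure $\mu\le B\pi$,
\[
\|\mu\cP^t-\pi\|_{\rm TV}\le\eta\qquad\text{whenever}\qquad t\ge C\log^{14}(NB/\eta).
\]
\end{theorem}

The action is far from convex: for $d=3$, its Hessian at zero has an eigenvalue of order $-1/\eps$.
We show that at typical fields a polylogarithmic $M$ nevertheless suffices in Assumption~\ref{Ass:stable}.

Partition $\Lambda$ into nested dyadic cubes.
Let $\langle F\rangle_j$ be the function obtained by averaging $F$ over each cube of side $h_j$.
Put $W=3\lambda\varphi^2+a$.
The next lemma is proved in Appendix~\ref{App:typical}, using Gaussian domination for upper tails and the Cram\'er--Rao and Griffiths inequalities for lower tails.

\begin{lemma}
\label{Lem:typical}
Under Assumption~\ref{Ass:phi4},
\begin{equation}
\label{subG}
\E_\pi e^{(g,\varphi)}\le e^{C(g,G_1g)},\qquad g\in V.
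\end{equation}
Moreover, for every $b\ge1$ there is $C_b$ with the following property.
For $\ell\ge\log N$, let $\cG$ be the set of fields such that
\begin{equation}
\label{typical}
|\langle\varphi\rangle_j|_\infty\le C_b\,\ell\,h_j^{-1/2},\qquad
|\langle W\rangle_j|_\infty\le C_b\,\ell^2h_j^{-1}\qquad\text{whenever }h_j\le1 .
\end{equation}
Then $\pi(\cG)\ge1-e^{-b\ell}$.
\end{lemma}

We now absorb the singular terms of the Bregman distance into its gradient and quartic terms.
This device comes from the variational method of Barashkov and Gubinelli~\cite{BG20}.

\begin{lemma}
\label{Lem:Bregman}
There is $C_b'\ge1$ such that, with $M=C_b'\ell^6$,
\begin{equation}
\label{Bregman}
\frac14\|v\|_M^2\le D_{U_M}(\varphi+v,\varphi)\le\frac34\|v\|_M^2+\frac\lambda2|v|_4^4,
\qquad\varphi\in\cG,\ v\in V.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $b$.
Expanding the action gives
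\begin{equation}
\label{expand}
D_U(\varphi+v,\varphi)=\frac12|\nabla v|^2+\frac\lambda4|v|_4^4+\frac12\int Wv^2+\lambda\int\varphi v^3 .
\end{equation}
For $F,g\in V$ and $0\le i\le J$, telescoping gives
\[
\int Fg=\int\langle F\rangle_i\,g+\sum_{j<i}\int\langle F\rangle_j\bigl(g-\langle g\rangle_{j+1}\bigr).
\]
The $L^1$ Poincar\'e inequality on cubes therefore yields
\begin{equation}
\label{tele}
\Bigl|\int Fg\Bigr|\lesssim|\langle F\rangle_i|_\infty|g|_1+\sum_{j<i}h_j|\langle F\rangle_j|_\infty|\nabla g|_1 .
\end{equation}

First take $F=W$ and $g=v^2$, and choose $i$ with $1/2<h_i\le1$.
We have $i\lesssim\ell$ and $|\nabla g|_1\lesssim|v||\nabla v|$.
By~\eqref{typical},
\[
\frac12\Bigl|\int Wv^2\Bigr|\le C\ell^2|v|^2+C\ell^3|v||\nabla v|\le\frac18|\nabla v|^2+C\ell^6|v|^2 .
\]

Next take $F=\varphi$ and $g=v^3$, so that $|g|_1\le|v||v|_4^2$ and $|\nabla g|_1\lesssim|\nabla v||v|_4^2$.
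Given $0<\varrho\le1$, let $i$ be the largest index with $h_i\le\varrho$, or $i=0$ if there is none.
Then~\eqref{typical} and~\eqref{tele} give
\begin{align*}
\lambda\Bigl|\int\varphi v^3\Bigr|
&\le C\ell\left(\varrho^{-1/2}|v|+\varrho^{1/2}|\nabla v|\right)|v|_4^2\\
&\le\frac\lambda4|v|_4^4+C\ell^2\left(\varrho^{-1}|v|^2+\varrho|\nabla v|^2\right).
\end{align*}
Choose $\varrho=c\ell^{-2}$ so that the coefficient of $|\nabla v|^2$ is at most $1/8$.

For $C_b'$ large enough, the sum of the last two terms of~\eqref{expand} is thus bounded in absolute value by
$\frac14|\nabla v|^2+\frac\lambda4|v|_4^4+\frac M4|v|^2$.
Adding $\frac M2|v|^2$ to~\eqref{expand} proves~\eqref{Bregman}.
\end{proof}

\begin{proposition}
\label{Prop:fact}
Under Assumption~\ref{Ass:phi4}, there are $c,C>0$ with the following property.
If $\mu\le B\pi$ has a density bounded away from zero and $\ell\ge\log(NB)$, then
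\[
\sumk\delta_k(\mu)\ge c\,\ell^{-10}\left(H(\mu)-Ce^{-2\ell}\right).
\]
\end{proposition}

\begin{proof}
We fix an absolute constant $b$ at the end of the proof; implicit constants may depend on it.
Take $\cG$ and $M$ from Lemmas~\ref{Lem:typical} and~\ref{Lem:Bregman}, and normalize the hat functions with $s=M$.

\emph{Step 1: the two assumptions on $\cG$.}
By~\eqref{Bregman} and Lemma~\ref{Lem:BPX}, Assumption~\ref{Ass:stable} holds on $\cG$ with $\sigma=1/(2C_0^2)$.
Since $M\ge1$ and $h_J\ge1$, \eqref{hats} gives $\|\psi_{j,x}\|_M^2\gtrsim h_j^d\max\{h_j^{-2},1\}$ on every level.
Each normalized hat function $\psi$ therefore satisfies
\[
|\psi|_4^4\lesssim\min\{h_j^{4-d},h_j^{-d}\}\le1 .
\]
Hat functions in one class have disjoint supports.
By~\eqref{Bregman} and~\eqref{iso}, the inequality of Assumption~\ref{Ass:local} thus holds on $\cG$ for all $|w_k|_\infty\le1$, with $\omega\lesssim1$.

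\emph{Step 2: the exceptional event.}
Let $z,z'$ be as in Lemma~\ref{Lem:ASM}, with $\theta=c_1\ell^{-4}$ for a small constant $c_1>0$.
Each entry of $\bR^+v$ is a linear functional $(g,v)$, and
\[
|(g,v)|\le\|v\|_{\AS}\le C_0M^{1/2}\|v\|_{s=1} .
\]
Hence $(g,G_1g)\le C_0^2M$.
We have $z=\bR^+\bR z+\Pi z$, and likewise for $z'$.
The laws of $\bR z$ and $\bR z'$ are at most $B\pi$, while $\Pi z$ and $\Pi z'$ are Gaussian with bounded covariance.
By~\eqref{subG}, every entry $Z$ of $z$ or $z'$ satisfies
\begin{equation}
\label{tail}
\Pr(|Z|>u)\lesssim Be^{-cu^2/M},\qquad u>0.
\end{equation}
There are at most $4N$ such entries, and $(M\ell)^{1/2}\lesssim\ell^4$.
For $c_1$ small, the event
\[
\bR z\in\cG,\qquad\theta|z'-z|_\infty\le1
\]
therefore fails with probability $\lesssim Be^{-b\ell}\le e^{-(b-1)\ell}$.
We also choose $c_1$ so that $\theta\le\sigma/(\omega+\sigma)$.
By Step~1 and~\eqref{rneg}, $r(\bR z,z'-z)\le0$ on this event.

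\emph{Step 3: the remainder.}
The quantities $\eps^{-2}$, $L^d$, $|a|$, and the squared supremum of each normalized hat function are all $\lesssim N$.
From~\eqref{expand} we obtain the crude bound
\[
|r(\bR z,z'-z)|\lesssim N^{c_2}M\left(1+|z|_\infty+|z'|_\infty\right)^4
\]
with an absolute constant $c_2$.
Together with~\eqref{tail}, this gives $(\E\,r^2)^{1/2}\lesssim e^{c_3\ell}$, where $c_3$ is also absolute.
Take $b=2c_3+7$.
By Step~2 and the Cauchy--Schwarz inequality, $\E\,r\lesssim e^{-3\ell}$.
Since $\theta\tau\approx\ell^{-10}$, the claim follows from~\eqref{ASM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:phi4}]
Replace $\mu$ by $(1-\eta/2)\mu+(\eta/2)\pi$.
This changes $\mu\cP^t$ by at most $\eta/2$ in total variation.
All iterates now lie between $(\eta/2)\pi$ and $B\pi$.
Let $\ell=\log(C_1NB/\eta)$ with a constant $C_1\ge2$.
Since $m,q\lesssim\ell$, Lemma~\ref{Lem:cycle} and Proposition~\ref{Prop:fact} show that $H_t=H(\mu\cP^t)$ satisfies
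\[
H_t-H_{t+1}\ge c\,\ell^{-13}\left(H_t-Ce^{-2\ell}\right).
\]
We may assume $c\le1$.
As $H_0\le\log B\le\ell$, it follows that
\[
H_t\le\ell\exp(-c\,t\,\ell^{-13})+Ce^{-2\ell}.
\]
For $C_1$ large and $t\ge C'\ell^{14}$, the right side is at most $\eta^2/2$.
Pinsker's inequality completes the proof.
\end{proof}

For a nonconstant observable $F\in L^4(\pi)$ and the stationary chain $(\varphi_t)$, put
\[
\tau_{\rm int}(F)=\sum_{t\ge0}\frac{|\Cov(F(\varphi_0),F(\varphi_t))|}{\Var_\pi F},\qquad
\kappa(F)=\frac{\|F-\E_\pi F\|_{L^4(\pi)}^2}{\Var_\pi F}.
\]

\begin{corollary}
\label{Cor:auto}
Under Assumption~\ref{Ass:phi4}, the V-cycle satisfies $\tau_{\rm int}(F)\lesssim\log^{14}(N\kappa(F))$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{Thm:phi4} to $\mu=(1+F_1)\pi$, where $|F_1|\le1$ and $\E_\pi F_1=0$.
It shows that the bilinear form $\Cov(F_1(\varphi_0),F_2(\varphi_t))$ has norm $\lesssim N\exp(-ct^{1/14})$ on $L^\infty\times L^\infty$.
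Its norm on $L^2\times L^2$ is at most one.
By the Riesz--Thorin theorem, its norm on $L^4\times L^4$ is $\lesssim N^{1/2}\exp(-ct^{1/14}/2)$.
The $t$th term of $\tau_{\rm int}(F)$ is therefore at most
\[
\min\{1,\ C\kappa(F)N^{1/2}\exp(-ct^{1/14}/2)\},
\]
and summation gives the claim.
\end{proof}

\begin{remark}
\label{Rem:local}
Coarse levels are necessary for such a bound.
Consider the magnetization $F=\int\varphi$, with $L$ fixed and $\eps$ small.
Inequality~\eqref{CR} below gives $\Var_\pi F\gtrsim L^d/\log N$.
With~\eqref{subG}, this yields $\kappa(F)\lesssim\log N$, so the V-cycle has $\tau_{\rm int}(F)\lesssim\log^{14}(1/\eps)$.

The conditional law of one site has curvature $\gtrsim\eps^{d-2}$ and hence variance $\lesssim\eps^{2-d}$.
A heat-bath update at a uniformly chosen site therefore has autocorrelation at least $1-C\eps^2N^{-1}\log N$ for $F$.
Its kernel is positive semidefinite, so by Jensen's inequality the autocorrelation at lag $t$ is at least the $t$th power of this number.
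Thus the single-site heat bath has $\tau_{\rm int}(F)\gtrsim\eps^{-2}/\log(1/\eps)$, measured in sweeps of $N$ updates.
\end{remark}

\section{Conclusion}
\label{Sec:Con}

We treated heat-bath updates as local solvers for the relative entropy and reduced the analysis of multigrid Monte Carlo to a stable decomposition and a local stability estimate for the action.
For uniformly convex gradient fields these hold everywhere and give a uniform rate.
For $\varphi^4_2$ and $\varphi^4_3$ they hold at typical fields after a polylogarithmic mass is added, which gives dynamic critical exponent zero in the continuum limit.

Several questions remain.
Our $\varphi^4$ results concern warm starts and equilibrium autocorrelations; they give neither a spectral gap nor a useful bound from a cold start.
The exponent $14$ is not optimized, and we do not know whether any logarithm is needed for $d=2$.
Finally, our proofs use multilinear interpolation and do not cover the W-cycle with piecewise constant interpolation studied in~\cite{GS89}.

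\appendix
\section{Technical proofs}
\label{App}

\subsection{Proof of Lemma~\ref{Lem:KR}}
\label{App:KR}
Identify measures with their densities.
The component $T_i$ depends only on $z_1,\dots,z_i$.
As a function of $z_i$, it is a conditional distribution function of $\nu$ followed by a conditional quantile function of $\rho$.
It is therefore increasing and locally absolutely continuous, with $\partial_iT_i>0$ almost everywhere.
The same holds for the components of $S_k(z)=z+\theta w_k(z)$.
Hence the change of variables formula for triangular maps~\cite{BKM} applies to $T$ and to $S_k$.

Both $\nu$ and $\rho$ have all moments, and the logarithms of their marginal densities grow at most polynomially.
Since $\partial_iT_i$ is a ratio of conditional densities, all integrals below are finite.
Put
\[
\Gamma_k=-\sum_{i\in\text{block }k}\int\log\partial_iT_i\,d\nu .
\]
From $T_\#\nu=\rho$ we obtain
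\begin{equation}
\label{KR1}
-H(\nu|\rho)=\sumk\Gamma_k+\int\bigl(\hat U(z+w)-\hat U(z)\bigr)d\nu .
\end{equation}
The Jacobian of $S_k$ is the product of $1-\theta+\theta\,\partial_iT_i$ over block $k$.
Concavity of the logarithm gives
\[
H((S_k)_\#\nu|\rho)-H(\nu|\rho)\le\theta\Gamma_k+\int\bigl(\hat U(z+\theta w_k)-\hat U(z)\bigr)d\nu .
\]
The map $S_k$ changes only block $k$, so $H((S_k)_\#\nu|\rho)\ge H(\nu_{-k}|\rho_{-k})$.
Sum over $k$ and eliminate $\sumk\Gamma_k$ by~\eqref{KR1}.
The linear terms $\theta(\hat U'(z),w)$ cancel, and the lemma follows.
\qed

\subsection{Proof of Lemma~\ref{Lem:BPX}}
\label{App:BPX}
The spans of the levels are nested.
Let $Q_j$ be the orthogonal projection onto the span of level $j$.
In one dimension, the error of linear interpolation vanishes at the nodes, and the lowest Dirichlet eigenvalue of a cell is at least $4h_j^{-2}$.
Since $Q_j$ is a tensor product of one-dimensional projections,
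\[
|v-Q_jv|\lesssim\min\{|v|,\ h_j^2|Av|\}.
\]
For $i\in\mathbb Z$ put $h_i=2^i\eps$, and let $v^{(i)}$ be the spectral component of $v$ for the eigenvalues of $A$ in $[h_i^{-2},4h_i^{-2})$.
As $Q_j$ preserves constants,
\[
h_j^{-1}|v-Q_jv|\lesssim\sum_i2^{-|i-j|}h_i^{-1}|v^{(i)}| .
\]
Young's convolution inequality gives $\sum_jh_j^{-2}|v-Q_jv|^2\lesssim|\nabla v|^2$.

Set $v_j=(Q_j-Q_{j+1})v$ for $j<J$, and $v_J=Q_Jv$.
These functions are orthogonal and sum to $v$.
Also $|v_j|\le|v-Q_{j+1}v|$ for $j<J$.
Write $v_j=\sum_xc_{j,x}\psi_{j,x}$.
The one-dimensional mass matrix is bounded below by $h_j/3$, so $h_j^d\sum_xc_{j,x}^2\le3^d|v_j|^2$.
By~\eqref{hats},
\[
\|v\|_{\AS}^2\le\sum_{j,x}c_{j,x}^2\|\psi_{j,x}\|_s^2
\lesssim\sum_{j<J}h_j^{-2}|v_j|^2+s\sum_{j\le J}|v_j|^2\lesssim\|v\|_s^2 .
\]
\qed

\subsection{Proof of Lemma~\ref{Lem:typical}}
\label{App:typical}
Write $\varphi=\bar\varphi+\varphi^\circ$, where $\bar\varphi$ is the spatial mean.
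Let $G^\circ$ be the inverse of $A$ on functions of mean zero, extended by zero on constants.
Let $g^\circ$ be its diagonal value.
We use two classical inequalities for ferromagnetic models.
\begin{itemize}
\item Gaussian domination on the even torus~\cite{FSS} states that
\begin{equation}
\label{GD}
\E_\pi e^{(g,\varphi^\circ)}\le e^{(g,G^\circ g)/2},\qquad g\in V.
\end{equation}
\item Griffiths' second inequality~\cite{Ginibre} gives $\Cov(\varphi(x)^2,\varphi(y)^2)\ge0$.
It holds for~\eqref{phi4} also when $a$ depends on the site.
\end{itemize}

\emph{Step 1: linear functionals.}
Split $g$ into its spectral components for $A<1$ and $A\ge1$.
Since $\pi$ is even, \eqref{Herbst} applies to the first component, and~\eqref{GD} applies to the second.
The Cauchy--Schwarz inequality then gives~\eqref{subG}.
In particular, $\E_\pi\bar\varphi^2\lesssim L^{-d}\le1$.

\emph{Step 2: Green functions.}
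The eigenvalues of $A$ are $\hat A(p)\approx|p|^2$, where $p\in(2\pi/L)\mathbb Z^d$ and $-\pi/\eps<p_i\le\pi/\eps$.
For $s\ge1$,
\begin{equation}
\label{diag}
\begin{aligned}
g_1-g_s&\le sL^{-d}\sum_p(\hat A(p)+1)^{-2}\lesssim s,\\
g^\circ-g_1&\le L^{-d}\sum_{p\ne0}\frac1{\hat A(p)(\hat A(p)+1)}\lesssim\log N .
\end{aligned}
\end{equation}
Fix a dyadic cube of side $h\le1$, and let $\chi$ be $h^{-d}$ times its indicator.
For $G=G^\circ$ or $G=G_s$ with $s\ge1$, the operator $S=\chi^{1/2}G\chi^{1/2}$ has trace $G(x,x)$.
We claim that
\begin{equation}
\label{HS}
\|S\|_{\HS}\le\vartheta:=Ch^{-1}\log N .
\end{equation}
Split $G$ at the frequency $|p|=1/h$.
The Hilbert--Schmidt norm of the low-frequency part of $S$ is at most its trace, which is
\[
\lesssim1+L^{-d}\sum_{0<|p|\le1/h}|p|^{-2}\lesssim h^{-1}\log N .
\]
By Parseval's identity and $\chi\le h^{-d}$, the squared norm of the high-frequency part is
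\[
\lesssim h^{-d}L^{-d}\sum_{|p|>1/h}|p|^{-4}\lesssim h^{4-2d}\le h^{-2}.
\]
This proves~\eqref{HS}.
Since $|\chi^{1/2}|=1$, we also have $(\chi,G_1\chi)\le\vartheta$.

\emph{Step 3: upper tail of the square.}
Let $X^\circ=(\chi,(\varphi^\circ)^2)$ and $t=1/(2\vartheta)$, and form $S$ with $G^\circ$.
For an independent standard Gaussian vector $\zeta$, \eqref{GD} gives
\[
\E_\pi e^{tX^\circ/2}=\E\,e^{\sqrt t(\chi^{1/2}\zeta,\varphi^\circ)}\le\E\,e^{t(\zeta,S\zeta)/2}
=\det(I-tS)^{-1/2}\le e^{tg^\circ/2+1/8}.
\]
Hence
\begin{equation}
\label{upper}
\pi(X^\circ\ge g^\circ+u\vartheta)\le e^{1/8-u/4},\qquad u\ge0 .
\end{equation}

\emph{Step 4: lower tail of the square.}
Put $s_*=\max\{1,3\lambda\E_\pi\varphi(0)^2+a\}$.
Translation invariance, \eqref{GD}, and Step~1 give $\E_\pi\varphi(0)^2\le g^\circ+C$.
By~\eqref{diag} and Assumption~\ref{Ass:phi4}, $s_*\lesssim\log N$.

Let $X=(\chi,\varphi^2)$.
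For $t\ge0$, let $\E_t$ denote expectation for the action $U^{(t)}=U+tX/2$.
By Griffiths' inequality, $\E_t\varphi(x)^2$ is nonincreasing in $t$.
The mean Hessian of $U^{(t)}$ is therefore at most $K_t:=A+s_*+t\chi$.
For $g,v\in V$, integration by parts gives
\[
0\le\E_t\bigl[(g,\varphi)-(v,(U^{(t)})')\bigr]^2\le\E_t(g,\varphi)^2-2(g,v)+(v,K_tv).
\]
Choosing $v=K_t^{-1}g$ yields the Cram\'er--Rao bound
\begin{equation}
\label{CR}
\E_t(g,\varphi)^2\ge(g,K_t^{-1}g).
\end{equation}
Consequently,
\[
-2\frac d{dt}\log\E_\pi e^{-tX/2}=\E_tX\ge\tr(\chi K_t^{-1})=\frac d{dt}\log\det K_t .
\]
Integrate up to $t=1/(2\vartheta)$, and form $S$ with $G_{s_*}$.
We obtain
\[
\E_\pi e^{-tX/2}\le\det(I+tS)^{-1/2}\le e^{-tg_{s_*}/2+1/16},
\]
and hence
\begin{equation}
\label{lower}
\pi(X\le g_{s_*}-u\vartheta)\le e^{1/16-u/4},\qquad u\ge0 .
\end{equation}

\emph{Step 5: union bound.}
There are at most $2N\le2e^\ell$ dyadic cubes, and $\vartheta\lesssim\ell/h$.
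Apply~\eqref{subG}, \eqref{upper}, and~\eqref{lower}, with $u$ a large multiple of $b\ell$, and use~\eqref{diag}.
With probability at least $1-e^{-b\ell}$, every dyadic cube of side $h\le1$ satisfies
\[
|\bar\varphi|\le C_b\ell^{1/2},\quad|(\chi,\varphi)|\le C_b\ell h^{-1/2},\quad
X^\circ\le g_1+C_b\ell^2h^{-1},\quad X\ge g_1-C_b\ell^2h^{-1}.
\]
Since $X=X^\circ+2\bar\varphi(\chi,\varphi)-\bar\varphi^2$, it follows after enlarging $C_b$ that $|X-g_1|\le C_b\ell^2h^{-1}$.
Finally,
\[
(\chi,W)=3\lambda(X-g_1)+(a+3\lambda g_1),
\]
and Assumption~\ref{Ass:phi4} gives~\eqref{typical}.
\qed

\end{document}
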